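\documentclass{amsart}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\phi{\varphi}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Sc{{\rm R}}
\def\Rc{{\rm Rc}}
\def\Fi{\mathsf F}
\def\fa{\mathsf a}
\def\fb{\mathsf b}
\def\cI{\mathcal I}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\ti{\tilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nil}{nil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\UW}{UW}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}

\begin{document}
\title[Volume growth under Ricci flow]{An integral estimate for the Ricci flow
and the volume growth of long time solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Ricci flows on closed manifolds which exist for all positive times,
with no assumption on curvature, diameter or injectivity radius. We bound the
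growth of the mutual information of the heat kernel by a curvature integral.
In dimension four, and in every dimension up to seven, this shows that the
volume grows at least like $t^{k/2-o(1)}$, where $k$ is the least dimension of
the nerve of a cover by virtually nilpotent open sets. Each of these exponents
is attained. In all dimensions we obtain a no local collapsing theorem for
large times, again with optimal exponents.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g(t))$ be a smooth solution of Hamilton's Ricci flow
$\partial_tg=-2\Rc$ \cite{Ha} on a closed connected manifold. It is
\emph{immortal} if it is defined for all $t\geq0$. Since $\Sc\geq-n/2t$, the
ratio $t^{-n/2}\vol(M,g(t))$ does not increase. When it tends to zero, one
expects $t^{-1}g(t)$ to collapse to a space of lower dimension, along fibres
with virtually nilpotent fundamental group. We show that the topology of $M$
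limits the rate of this collapse.

Call a path connected open set $U\subset M$ \emph{virtually nilpotent} if the
image of $\pi_1(U)$ in $\pi_1(M)$ is. Let $\nil(M)\in\{0,\dots,n\}$ be the
least $k$ for which $M$ has a cover by such sets of multiplicity at most $k+1$.

\begin{theo}\label{main}
Every immortal Ricci flow on a closed manifold of dimension $n\leq7$ satisfies
\[
 \liminf_{t\to\infty}\frac{\log\vol(M,g(t))}{\log t}\ \geq\ \frac{\nil(M)}2 .
\]
For arbitrary $n$ this holds with $\nil(M)-\lfloor n/8\rfloor$ in place of
$\nil(M)$.
\end{theo}

We have $\nil(M)\geq1$ unless $\pi_1(M)$ is virtually nilpotent. By Gromov's
vanishing theorem \cite{Gr}, $\nil(M)\geq k$ if $H^k(M;\R)$ contains a nonzero
bounded class. The exponent $k/2$ is attained by flat manifolds ($k=0$), by
products of a Sol manifold and a flat torus ($k=1$), and by $N^k\times T^{n-k}$
with $N$ hyperbolic ($k\geq2$). Thus every immortal solution on
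$N^3\times S^1$ has volume at least $t^{3/2-o(1)}$, although this manifold
collapses with bounded curvature.

Theorem \ref{main} follows from two statements which involve no topology.
Let $K(x,t;y,s)$ be the heat kernel, and let
$d\nu_{x,t;s}=K(x,t;\cdot,s)\,d\mu_{g(s)}$. We use the distance of Fang and Li
(see \cite{FL} and \cite[(2.1)]{Li}), which on a time slice is
\[
 d^*_T(x,x')=\inf_{0<r\leq\sqrt T}\max\big\{r,\,
 W_1^{g(T-r^2)}(\nu_{x,T;T-r^2},\nu_{x',T;T-r^2})\big\}.
\]
Here $W_1$ is the Wasserstein distance. The Urysohn width $\UW_{k-1}$ of a
compact metric space is the infimum of the numbers $w$ such that there is an
open cover of multiplicity at most $k$ by sets of diameter less than $w$.

\begin{theo}\label{width}
Let $g(t)$ be immortal, $1\leq k\leq n$ and $w,\ep>0$. If $T$ is large enough
and $\UW_{k-1}(M,d^*_T)\geq w\sqrt T$, then
\[
 \vol(M,g(T/4))\geq T^{\frac12(k-\lfloor n/8\rfloor)-\ep}.
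\]
\end{theo}

So for $n\leq7$, volume growth of order below $k/2$ forces collapse to
dimension at most $k-1$, in the sense of width. The local version uses the
Fisher form
\[
 \Fi(x,t;\tau)=2\tau\int_M\nabla_x\log K\otimes\nabla_x\log K\;d\nu_{x,t;t-\tau}.
\]
Its eigenvalues lie in $[0,1]$. Those which are not small count the directions
at $x$ that are seen by solutions of the heat equation at scale $\sqrt\tau$
(Lemma \ref{fisher}). Let $\cN_{x,t}(\tau)$ denote the pointed Nash entropy.

\begin{theo}\label{nlc}
Let $g(t)$ be immortal, in any dimension $n$. Let $0\leq k\leq n$, $A\geq2$ and
$\ep>0$. If $T$ is large enough, and $\Fi(x,T;T/A)$ has at least $k$
eigenvalues $\geq1/A$, then
\[
 \cN_{x,T}(T/2)\geq-\Big(\frac{n-k}2+\ep\Big)\log T,
 \qquad \vol(M,g(T/2))\geq T^{\frac k2-\ep}.
\]
\end{theo}

This is the rate of collapse of a product in which the other $n-k$ directions
form a static Ricci flat factor. There is also an estimate from above.

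\begin{theo}\label{cover}
Let $g(t)$ be immortal and $w,\ep>0$. For large $T$, the space $(M,d^*_T)$ is
covered by at most $T^{\frac n{16}+\ep}$ balls of radius $w\sqrt T$.
\end{theo}

All of these come from one integral estimate, Theorem \ref{key}. We do not know
whether the factors $T^{-\ep}$ can be removed, or whether the loss for $n\geq8$
is real. We also do not settle a question suggested by the estimates of
\cite{Si}, namely whether a four manifold of negative Euler characteristic can
carry an immortal solution at all.

\section{Background, previous results and notation}

Simon \cite{Si} proved integral curvature estimates which hold for every closed
four dimensional solution. He applied them to finite time singularities with
bounded scalar curvature, which were also studied in \cite{BZ}. According to
\cite{OA}, such singularities do not occur in dimension four. Unconditional
$L^1$ curvature bounds on finite time intervals are given in \cite{FL,Li}. The
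constants in all of these estimates depend on the length of the time interval.

For immortal solutions, Bamler \cite{Ba2} described the noncollapsed part.
Results on the collapsed part usually assume curvature bounds: see \cite{Lo},
and \cite{FZZ,ZZ} for dimension four. In dimension three these bounds are a
theorem \cite{Ba4}. Ilmanen and Knopf \cite{IK} bounded the length of homology
classes of infinite order from below, along any solution. For the
K\"ahler--Ricci flow, the volume grows like $t$ to the power of the numerical
dimension. Theorem \ref{width} is thus a Riemannian analogue of the fact that
the Kodaira dimension is at most the numerical dimension.

We rely on the heat kernel estimates of Perelman \cite{Pe}, Hein and Naber
\cite{HN} and Bamler \cite{Ba1}. Chow and Koirala \cite{CK} used the Fisher form
to construct splitting maps, and Lemmas \ref{fisher} and \ref{split} below
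should be regarded as versions of their results. The model for Theorem
\ref{key} is Ruelle's inequality \cite{Ru}, which bounds entropy production by
rates of expansion.

\medskip\noindent{\bf Notation.}
$C$ denotes constants depending only on $n$, and further dependence is
indicated. We write $\Box=\partial_t-\Delta$, and call $\phi$ a \emph{heat
solution} if $\Box\phi=0$. Every smooth function satisfies
$\Box|\nabla\phi|\leq|\nabla\Box\phi|$ weakly. Every conjugate heat flow
$\nu_t$ satisfies $\frac d{dt}\int\phi\,d\nu_t=\int\Box\phi\,d\nu_t$.

Fix $(x,t)$ and a heat solution $\phi$. Let $v(\sigma)$ be the variance of
$\phi(\cdot,t-\sigma)$ with respect to $\nu=\nu_{x,t;t-\sigma}$. Then
\begin{equation}\label{var}
 v(0)=0,\qquad v'=2\int|\nabla\phi|^2d\nu,\qquad v''=4\int|\nabla^2\phi|^2d\nu .
\end{equation}
So $v$ is convex. This gives the Poincar\'e inequality of \cite{HN} and its
reverse:
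\begin{equation}\label{poin}
 2\sigma|\nabla\phi|^2(x,t)\leq v(\sigma)\leq2\sigma\int|\nabla\phi|^2d\nu .
\end{equation}

Now let $\nu_T$ be any probability measure at time $T$. For $t<T$ put
\[
 \nu_t=\int\nu_{x,T;t}\,d\nu_T(x)=e^{-f}\mu_{g(t)},\qquad
 S=\Rc+\nabla^2f,\qquad \ell(t)=\min\{t,T-t\},
\]
\[
 H(t)=\int f\,d\nu_t,\qquad
 \cF(t)=\int(\Sc+|\nabla f|^2)\,d\nu_t=\int\tr S\,d\nu_t .
\]
For a tensor field at time $t$, $\|\cdot\|$ is the norm in $L^2(\nu_t)$.
By Jensen's inequality, $H(t)\leq\log\vol(M,g(t))$. Perelman's formulas
\cite{Pe} and the bound $\Sc\geq-n/2t$ give
\begin{equation}\label{per}
 H'=-\cF,\quad \cF'=2\|S\|^2,\quad -\frac n{2t}\leq\cF\leq\frac n{2(T-t)},
 \quad \|\nabla f\|^2\leq\frac n\ell .
\end{equation}
Integrating $\ell\cF'$ by parts, we get
\begin{equation}\label{Sint}
 \int_{t_1}^{t_2}\|\ell S\|^2\,\frac{dt}\ell\leq
 C\Big(1+\int_{t_1}^{t_2}\frac{dt}\ell\Big).
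\end{equation}
For the conjugate heat flow $s\mapsto\nu_{x,t;s}$ we write $H_{x,t}(s)$ and
$\cF_{x,t}(s)$. Then
$\cN_{x,t}(\tau)=H_{x,t}(t-\tau)-\frac n2\log(4\pi e\tau)$.

We quote the following facts. None of them assumes noncollapsing.

(B1) The $W_1$ distance of two conjugate heat flows is nondecreasing in time
\cite{MT,Ba1}. Hence $d^*_T$ is a metric, and $d^*_T\leq d_{g(T)}$.

(B2) Let $\nu=\nu_{x,t;t-\tau}$. Then $\iint d^2_{g(t-\tau)}\,d\nu\,d\nu\leq
c_n^2\tau$ for a dimensional constant $c_n\geq1$ \cite[\S3]{Ba1}. So there is a
point $z$, called a \emph{centre}, with $\int d^2(z,\cdot)\,d\nu\leq c_n^2\tau$.

(B3) Suppose also that $t\geq3\tau$, and put $H_0=H_{x,t}(t-\tau)$. Let
$\mathbb B_A$ be the $g(t-\tau)$-ball about $z$ of radius $A\sqrt\tau$, where
$A\geq1$. Then
\[
 K(x,t;\cdot,t-\tau)\leq Ce^{-H_0},\qquad
 \vol\mathbb B_A\leq Ce^{H_0+CA^2},\qquad
 \nu(M\setminus\mathbb B_A)\leq Ce^{-A^2/16}.
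\]
These are, respectively, Theorem 7.1, Theorem 8.1 together with Corollary 5.11,
and Theorem 3.14 of \cite{Ba1}.

\section{Integral inequalities for one heat kernel}

In this section $(x,t)$ is fixed. We write $\Fi(\sigma)=\Fi(x,t;\sigma)$ and
$\delta(\sigma)=\delta(x,t;\sigma)=\tr\Fi(\sigma)$. Spatial integrals are taken
at time $t-\sigma$ against $\nu=\nu_{x,t;t-\sigma}$. The gradient
$\nabla\log K$ without subscript refers to the second space variable.

\begin{lemma}\label{fisher}
For $w\in T_xM$,
\[
 \Fi(\sigma)(w,w)=\sup_\phi\frac{2\sigma\,(\partial_w\phi(x,t))^2}{v(\sigma)},
\]
where $\phi$ runs over the nonconstant heat solutions on $[t-\sigma,t]$. The
form $\Fi(\sigma)$ is nonincreasing in $\sigma$, and
$0\leq\Fi(\sigma)\leq g(t)$.
\end{lemma}

\begin{proof}
The function $\eta_w=\partial_w\log K$ has mean zero, and
$\partial_w\phi(x,t)=\int\phi\,\eta_w\,d\nu$. So the formula is the
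Cauchy--Schwarz inequality together with its case of equality. The rest holds
because $v(\sigma)/\sigma$ is nondecreasing, and by \eqref{poin}.
\end{proof}

The next three lemmas are stated at scale one, for a flow defined on $[t-2,t]$.

\begin{lemma}\label{split}
Let $\kappa,q,\gamma\in(0,1]$. Suppose that $m$ eigenvalues of $\Fi(2)$ are at
least $\gamma$, and that $\delta(\kappa)-\delta(2)\leq q\gamma$. Then there are
heat solutions $Z_1,\dots,Z_m$ on $[t-2,t]$ such that, with
$G_{ab}=\langle\nabla Z_a,\nabla Z_b\rangle$ and for $\sigma\in[\kappa,1]$,
\[
 \int Z_a^2\,d\nu\leq2\sigma,\qquad \int|\nabla Z_a|^2d\nu\leq2,
\]
\[
 \int_\kappa^1\!\!\int|\nabla^2Z_a|^2d\nu\,d\sigma\leq q,\qquad
 \int_\kappa^1\!\!\int|G-I|\,d\nu\,d\sigma\leq C\sqrt q .
\]
\end{lemma}

\begin{proof}
Choose eigenvectors $w_1,\dots,w_m$ for these eigenvalues, orthogonal for
$g(t)$ and orthonormal for $\Fi(2)$. Let $Z_a=4\eta_{w_a}$ at time $t-2$. For a
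unit vector $c\in\R^m$ put $\phi=\sum c_aZ_a$ and $w=\sum c_aw_a$. Then
\[
 \phi(x,t)=0,\qquad\partial_w\phi(x,t)=1,\qquad v(2)=4,\qquad|w|^2\leq1/\gamma.
\]
For $\sigma\in[\kappa,2]$ the form $\Fi(\sigma)-\Fi(2)$ is nonnegative with
trace at most $q\gamma$. Hence $\Fi(\sigma)(w,w)\leq1+q$. Lemma \ref{fisher} and
convexity give
\[
 2\sigma(1-q)\leq v(\sigma)\leq2\sigma .
\]
So $v'(\kappa)\geq2(1-q)$ and $v'(1)\leq v(2)-v(1)\leq2(1+q)$. By \eqref{var},
$\int|\nabla\phi|^2d\nu$ is within $q$ of $1$ on $[\kappa,1]$, and
$\int_\kappa^1\int|\nabla^2\phi|^2\leq q$. The Poincar\'e inequality applied to
$|\nabla\phi|$ now gives $\int_\kappa^1\int\big||\nabla\phi|^2-1\big|\leq
C\sqrt q$. The bound on $G$ follows by polarisation.
\end{proof}

\begin{lemma}\label{earlier}
Under the hypotheses of Lemma \ref{split} with $\kappa=\frac14$,
\[
 4\int_{1/4}^{1/2}\!\int\delta(z,t-\sigma;\tfrac12)\,d\nu(z)\,d\sigma\geq
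 m-Cq^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $r=t-\sigma$. By \eqref{var}, the covariance matrix of $Z$ with respect to
$\nu_{z,r;r-1/2}$ is
\[
 \hat G(z,r)=2\int_{r-1/2}^r\int G\,d\nu_{z,r;s}\,ds .
\]
The semigroup property gives $\int|\hat G-I|\,d\nu\leq C\sqrt q$. So $G$ and
$\hat G$ are both within $q^{1/4}$ of $I$, except on a set of points
$(z,\sigma)$ of measure at most $Cq^{1/4}$. Off this set, Lemma \ref{fisher}
shows that $\Fi(z,r;\frac12)\geq(1+q^{1/4})^{-1}\sum dZ_a\otimes dZ_a$. Take the
trace.
\end{proof}

Let $h^\tau$ be the heat solution on $[t-\tau,t]$ with initial value
$\log K(x,t;\cdot,t-\tau)$, and put
$e(\sigma)=2\sigma\int|\nabla\log K|^2d\nu$. On Euclidean space $e=\delta$ and
$2\tau\nabla h^\tau=2\sigma\nabla\log K$. The following lemma is a stable
version of this.

\begin{lemma}\label{gauss}
Let $\kappa\in(0,1)$ and $p=\delta(\kappa)-\delta(2)$. Then
\begin{multline*}
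 \Big(\iint_{\kappa\leq\sigma\leq\tau\leq1}\int
 \big|2\tau\nabla h^\tau-2\sigma\nabla\log K\big|\,d\nu\,d\sigma\,d\tau\Big)^2\\
 \leq32\int_\kappa^1(e-\delta)\,d\sigma+C(\kappa)\,p^{1/8}.
\end{multline*}
\end{lemma}

\begin{proof}
We use $p$ only as an upper bound for $\delta(\kappa)-\delta(2)$, so we may
assume $p>0$. Suppose first that $p\leq1$. Let $m$ be the number of eigenvalues
of $\Fi(2)$ which are at least $\sqrt p$, and apply Lemma \ref{split} with
$q=\gamma=\sqrt p$. Note that $\delta\leq m+C\sqrt p$ on $[\kappa,1]$.

Let $N=p^{-1/16}$ and $\psi(z)=\max\{-N,\min\{z,N\}\}$, and put
\[
 V=\sum\psi(Z_a)\nabla Z_a,\qquad V_0=\sum Z_a\nabla Z_a .
\]
Integration by parts gives
\[
 \frac1{2\sigma}\int|2\sigma\nabla\log K+V|^2d\nu
 =e-2\int\Div V\,d\nu+\frac1{2\sigma}\int|V|^2d\nu .
\]
Since $\int Z_a^2d\nu\leq2\sigma$, we have $\nu(|Z_a|\geq N)\leq2N^{-2}$ and
\begin{align*}
 \int\Div V\,d\nu&\geq m-CN^{-2}-C\int\big(|G-I|+N|\nabla^2Z|\big)d\nu,\\
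 \frac1{2\sigma}\int|V|^2d\nu&\leq m+\frac{CN^2}\kappa\int|G-I|\,d\nu .
\end{align*}
Therefore
\begin{equation}\label{gausspf}
 \int_\kappa^1\frac1{2\sigma}\int|2\sigma\nabla\log K+V|^2d\nu\,d\sigma
 \leq\int_\kappa^1(e-\delta)\,d\sigma+C(\kappa)p^{1/8}.
\end{equation}
If $p>1$, take $m=0$ and $V=V_0=0$. Then \eqref{gausspf} holds because
$\delta\leq n$.

By the Cauchy--Schwarz inequality,
\[
 \int|V-V_0|\,d\nu\leq C\Big(N^{-2}+\int|G-I|\,d\nu\Big)^{1/2},
\]
and the integral of this over $[\kappa,1]$ is at most $Cp^{1/16}$. Hence the
function $y(\sigma)=\int|2\sigma\nabla\log K+V_0|\,d\nu$ satisfies
\[
 \Big(\int_\kappa^1y\Big)^2\leq4\int_\kappa^1(e-\delta)+C(\kappa)p^{1/8}.
\]

Finally let $\phi=2\tau h^\tau+\frac12|Z|^2$. Then $\Box\phi=-|\nabla Z|^2$, so
$\Box|\nabla\phi|\leq2|\nabla Z||\nabla^2Z|$. At time $t-\tau$ we have
$\int|\nabla\phi|\,d\nu=y(\tau)$. So at time $t-\sigma$ we have
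$\int|\nabla\phi|\,d\nu\leq y(\tau)+Cp^{1/4}$. As
$\nabla\phi=2\tau\nabla h^\tau+V_0$, the inner integral in the statement is at
most $y(\tau)+y(\sigma)+Cp^{1/4}$. Integrate and square.
\end{proof}

\begin{lemma}\label{L8}
If the flow is defined on $[0,t]$, $t\geq3\tau$ and $0<\sigma<\tau$, then
$\int|\nabla h^\tau|^8d\nu\leq C(\tau-\sigma)^{-4}$.
\end{lemma}

\begin{proof}
Put $\psi=\log K(x,t;\cdot,t-\tau)+H_0$. By (B3), $\psi\leq C$ and
\[
 \nu_{x,t;t-\tau}(\psi\leq-\lambda)\leq Ce^{-\lambda+CA^2}+Ce^{-A^2/16}.
\]
Taking $A^2$ to be a small multiple of $\lambda$, we see that
$\int\psi^8d\nu_{x,t;t-\tau}\leq C$. By \eqref{poin} and Jensen's inequality,
\[
 |\nabla h^\tau|^8(z,t-\sigma)\leq(\tau-\sigma)^{-4}
 \int\psi^8\,d\nu_{z,t-\sigma;t-\tau}.
\]
Integrate in $z$.
\end{proof}

\section{An integral inequality for the mutual information}

Let the flow be defined on $[0,T]$, and let $\nu_t,f,S,\ell$ be as in Section
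2. For $0<s<t\leq T$ define
\[
 \cI(s,t)=H(s)-\int H_{x,t}(s)\,d\nu_t(x).
\]
This is the mean relative entropy of $\nu_{x,t;s}$ with respect to $\nu_s$, so
it is nonnegative.

Fix $t$ and $\sigma$. At time $t-\sigma$ put
$\rho_x=e^fK(x,t;\cdot,t-\sigma)$ and $\xi=\nabla\log\rho_x$. For a function
$q(x,z)$ we write
\[
 \E_zq=\int q(x,z)\rho_x(z)\,d\nu_t(x),\qquad
 \E q=\int\E_zq\,d\nu_{t-\sigma}(z)=\iint q\,d\nu_{x,t;t-\sigma}\,d\nu_t .
\]
Define the tensor field $B=\E_z(\xi\otimes\xi)$ and the numbers
\[
 \cD(t,\sigma)=\int\delta(x,t;\sigma)\,d\nu_t(x),\qquad
 \fa(t,\sigma)=\frac{\cD(t,\sigma)}{2\sigma},\qquad
 \fb(t,\sigma)=\E|\xi|^2 .
\]
The mean dimension $\cD$ lies in $[0,n]$ and is nonincreasing in $\sigma$.
Differentiating the identity $\int\rho_x\,d\nu_t(x)=1$ gives $\E_z\xi=0$ and
$\E_z\nabla\xi=-B$.

\begin{lemma}\label{deriv}
Let $s=t-\sigma$ and $\cG(t,\sigma)=\int\cF_{x,t}(s)\,d\nu_t(x)$. Then
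\[
 \cG=\cF(s)+\fb,\qquad-\partial_\sigma\cG\geq2\|S(s)+B\|^2,
\]
\[
 0\leq\partial_s\cI=\fb\leq\frac n{2\sigma}+\frac n{2s},\qquad
 0\leq-\partial_t\cI=\fa\leq\frac n{2\sigma}.
\]
\end{lemma}

\begin{proof}
The first identity follows from $\nabla\log K=\xi-\nabla f$ and $\E_z\xi=0$. By
\eqref{per} for each kernel, $-\partial_\sigma\cG=2\E|S-\nabla\xi|^2$. Jensen's
inequality for $\E_z$ gives the second claim. Again by \eqref{per},
$\partial_s\cI=\cG-\cF(s)$, with the stated bound. The last claim holds because
$\Box_{x,t}H_{x,t}(s)=\int|\nabla_xK|^2K^{-1}d\mu_{g(s)}$.
\end{proof}

We need the difference $\fb-\fa$, which will be much smaller than either term.
Let $t<T$. From now on $\sigma=\lambda\tau$ with $0<\lambda\leq1$, and $h=h_x$
is the function $h^\tau$ based at $(x,t)$. At time $t-\sigma$ define
\[
 P=2\tau\,\E_z(\xi\otimes\nabla h),\qquad
 Q(t,\tau)=\int_0^1\|S(t-\sigma)\|\,\|P\|\,d\lambda .
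\]

\begin{lemma}\label{ident}
We have
\[
 (\fb-\fa)(t,\tau)=-\int_0^1\!\int\langle S,P\rangle\,d\nu_{t-\sigma}\,d\lambda,
 \qquad\Big|\int\tr P\,d\nu_{t-\sigma}-\cD(t,\tau)\Big|\leq2\tau Q .
\]
\end{lemma}

\begin{proof}
For $r=t-\sigma$ put
\[
 c(r)=\E\langle\xi,\nabla h\rangle
 =\iint\langle\nabla\rho_x,\nabla h_x\rangle\,d\nu_r\,d\nu_t(x).
\]
Let $\Delta_f=\Delta-\nabla f\cdot\nabla$. The operator
$\partial_r-\mathcal L_{\nabla f}$ annihilates the measure $\nu_r$. It maps $g$
to $-2S$, $\rho_x$ to $-\Delta_f\rho_x$, and $h_x$ to $\Delta_fh_x$. The last
two contributions to $c'$ cancel, since $\Delta_f$ is self-adjoint. Hence
\[
 c'(r)=2\,\E\,S(\xi,\nabla h)=\frac1\tau\int\langle S,P\rangle\,d\nu_r .
\]
At the initial time, $c(t-\tau)=\E\langle\xi,\xi-\nabla f\rangle=\fb(t,\tau)$.
Since $c(r)=-\E\Delta_fh$, the limit of $c(r)$ as $r\to t$ is
$-\int(\Delta_fh_x)(x,t)\,d\nu_t(x)$. Now
\[
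 h_x(z,t)=\int K(z,t;y,t-\tau)\log K(x,t;y,t-\tau)\,d\mu_{g(t-\tau)}(y).
\]
So the vector field $X(x)=(\nabla h_x)(x,t)$ satisfies
\[
 \Div X-\langle\nabla f,X\rangle=(\Delta_fh_x)(x,t)+\frac{\delta(x,t;\tau)}{2\tau}.
\]
The left side has integral zero against $\nu_t$. Thus $c(r)\to\fa(t,\tau)$, and
both claims follow.
\end{proof}

We now average over times and scales. Let $[t_1,t_2]\subset(0,T)$. A
\emph{scale function} is a $C^1$ function $\vartheta$ on this interval with
$0<\vartheta\leq\ell$ and $|\vartheta'|\leq\vartheta/\ell$. A \emph{window} is a
pair $(\theta_1,\theta_2)$ with $0<2\theta_1\leq\theta_2\leq\frac18$. Put
\[
 L=\log\frac{\theta_2}{\theta_1},\qquad \Lambda=1+\int_{t_1}^{t_2}\frac{dt}\ell,
\]
\[
 \overline q(t)=\frac1L\int_{\theta_1\vartheta(t)}^{\theta_2\vartheta(t)}
 q(t,\tau)\,\frac{d\tau}\tau,\qquad
 \langle q\rangle=\frac1\Lambda\int_{t_1}^{t_2}\overline q\,\frac{dt}\ell .
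\]
Thus $\langle\cdot\rangle$ is integration against a measure of mass less than
one.

\begin{lemma}\label{crude}
For every scale function and window, and for $0<\lambda<1$ and $|\beta|\leq1$,
\begin{gather}
 \Lambda\big\langle\|\ell(t)S(t-\sigma)-\beta g\|^2\big\rangle\leq
 \int_{t_1}^{t_2}\|\ell S-\beta g\|^2\,\frac{dt}\ell+C\theta_2\Lambda+C
 \leq C\Lambda,\label{c1}\\
 \big\langle\|2\sigma B\|^2\big\rangle\leq
 \big\langle2\sigma\fb(t,\sigma)\big\rangle+C(\theta_2+L^{-1})\leq C,\label{c2}\\
 \Big\langle\int|P|^{8/3}d\nu_{t-\sigma}\Big\rangle\leq
 C\big(\lambda(1-\lambda)\big)^{-4/3},\label{c3}\\
 \big\langle\ell\,|\fb-\fa|(t,\tau)\big\rangle\leq\langle\ell Q\rangle\leq C.
 \label{c4}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{c1}, fix $\omega=\sigma/\vartheta(t)\leq\theta_2$ and substitute
$r=t-\omega\vartheta(t)$. Both $dr/dt$ and $\ell(r)/\ell(t)$ are within $\omega$
of $1$, and $r$ lies in $[t_1-\ell(t_1)/8,t_2]$. Now apply \eqref{Sint}, on
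$[t_1,t_2]$ and on the additional interval.

By Lemma \ref{deriv},
\[
 \|2\sigma(S+B)\|^2\leq2\sigma\cG-\sigma\partial_\sigma(2\sigma\cG).
\]
As $|2\sigma\cG|\leq n$, the last term has average at most $2n/L$ in absolute
value. Also $|2\sigma\cF(t-\sigma)|\leq C\theta_2$, and
$\langle\|2\sigma S\|^2\rangle\leq C\theta_2^2$ by \eqref{c1}. This proves
\eqref{c2}.

We have $|P|^2\leq4\tau^2\tr B\cdot\E_z|\nabla h|^2$. By H\"older's inequality
and Lemma \ref{L8}, the $L^{8/3}$ norm of $P$ is at most
$C\|\sigma B\|^{1/2}(\lambda(1-\lambda))^{-1/2}$. So \eqref{c3} follows from
\eqref{c2}. Finally, \eqref{c4} follows from Lemma \ref{ident}, \eqref{c1} and
\eqref{c3}, because $(\lambda(1-\lambda))^{-1/2}$ is integrable.
\end{proof}

We write $\overline\cI(t)$ for the average of $\cI(t-\tau,t)$. The point of the
next theorem is that the coefficients are exact.

\begin{theo}\label{key}
For every $\ep>0$ there is $\theta=\theta(n,\ep)>0$ with the following property.
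Take the window $(\theta^2,\theta)$. Then for every solution on $[0,T]$, every
$\nu_T$, every scale function and every constant $\beta\in[-1,1]$,
\[
 \overline\cI(t_2)-\overline\cI(t_1)\leq\int_{t_1}^{t_2}
 \Big[\|\ell S-\beta g\|^2+
 \Big(\frac14-\beta-\frac{\ell\vartheta'}{2\vartheta}\Big)\overline\cD
 +\ep\Big]\frac{dt}\ell+C .
\]
\end{theo}

\begin{proof}
Fix $\kappa\in(0,\frac14)$ and $N\geq1$. We write $o(1)$ for terms bounded by a
function of $n,\kappa,N,\theta$ which tends to zero with $\theta$. Put
$[q]=\langle\int_\kappa^{1-\kappa}q\,d\lambda\rangle$.

Since $\cD$ is monotone and bounded, the average over the window of
$\cD(t,\sigma)-\cD(t,\tau)\geq0$ is at most $nL^{-1}\log(1/\lambda)$. We combine
this with \eqref{c4}, also for the window $(\lambda\theta^2,\lambda\theta)$, and
with Lemma \ref{ident}. Uniformly in $\lambda\in[\kappa,1]$, this gives
\begin{equation}\label{traces}
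 \big\langle|2\sigma\fb(t,\sigma)-\cD(t,\tau)|\big\rangle=o(1),\qquad
 \Big\langle\Big|\int\tr P\,d\nu_{t-\sigma}-\cD(t,\tau)\Big|\Big\rangle=o(1).
\end{equation}

\emph{Step 1. The vector $Y=2\tau\nabla h-2\sigma\xi$ satisfies
$[\tau^{-1/2}\E|Y|]=o(1)$.} Let
\[
 \Phi(t,\tau)=\int_\kappa^1\tau^{-1/2}\,
 \E\big|2\tau\nabla h-2\sigma\nabla\log K\big|\,d\lambda .
\]
Apply Lemma \ref{gauss} at a scale $\tau_0$, with $\kappa/2$ in place of
$\kappa$, and integrate against $\nu_t$. The integral of $e-\delta$ is
$2\sigma(\fb-\fa+\|\nabla f\|^2)$. By Jensen's inequality,
\begin{align*}
 \Big(\int_{\tau_0/2}^{\tau_0}\Phi\,\frac{d\tau}\tau\Big)^2
 &\leq C\int_{\kappa\tau_0/2}^{\tau_0}
 \big(|\fb-\fa|(t,\sigma)+\|\nabla f\|^2\big)\,d\sigma\\
 &\quad+C(\kappa)\big(\cD(t,\kappa\tau_0/2)-\cD(t,2\tau_0)\big)^{1/8}.
\end{align*}
Average over $t$, and over $\tau_0$ in the window $(\theta^2,2\theta)$. The
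right side is $o(1)$, by \eqref{c4}, \eqref{per} and the monotonicity of $\cD$.
By Fubini's theorem $\langle\Phi\rangle=o(1)$. The claim follows, since
$\xi-\nabla\log K=\nabla f$ and $\tau\|\nabla f\|^2\leq C\theta$.

\emph{Step 2. We have $[\int|P-2\sigma B|\,d\nu_{t-\sigma}]=o(1)$.} Write
\[
 \tau^{-1}\E|Y|^2=2\,\E\langle Y,\nabla h\rangle-2\lambda\,\E\langle Y,\xi\rangle .
\]
For $\lambda\in[\kappa,1-\kappa]$, Lemmas \ref{L8} and \ref{deriv} show that
$\tau^{1/2}\nabla h$ is bounded in $L^8$, and that $\tau^{1/2}\xi$ and
$\tau^{-1/2}Y$ are bounded in $L^2$. Here the measure is $[\E\,\cdot\,]$, and
the bounds depend only on $n$ and $\kappa$. By Step 1 and interpolation,
$\tau^{-1/2}Y$ is $o(1)$ in $L^{8/7}$. So the first term contributes $o(1)$. So
does the second, by \eqref{traces} and the identity
\[
 \E\langle Y,\xi\rangle=\int\tr P\,d\nu_{t-\sigma}-2\sigma\fb(t,\sigma).
\]
Hence $[\tau^{-1}\E|Y|^2]=o(1)$. As $P-2\sigma B=\E_z(\xi\otimes Y)$, the claim
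follows from the Cauchy--Schwarz inequality.

\emph{Step 3.} Let $S'=\ell(t)S(t-\sigma)-\beta g$. By Lemma \ref{ident} and
\eqref{c4},
\[
 \big\langle\ell(\fb-\fa)\big\rangle\leq
 \Big\langle\int_0^1\!\int|S'||P|\,d\nu_{t-\sigma}\,d\lambda\Big\rangle
 -\beta\langle\cD\rangle+C\theta .
\]
By \eqref{c1} and \eqref{c3}, the values $\lambda\notin[\kappa,1-\kappa]$
contribute at most $C\sqrt\kappa$, and the set $\{|P|>N\}$ contributes at most
$CN^{-1/3}$. Elsewhere we have
\[
 |P|\leq|2\sigma B|+\min\{|P-2\sigma B|,N\},
\]
and the last term is $o(1)$ in $L^2$ by Step 2. Now use
$|S'||2\sigma B|\leq|S'|^2+\frac14|2\sigma B|^2$, together with \eqref{c1},
\eqref{c2} and \eqref{traces}. We obtain
\begin{align*}
 \int_{t_1}^{t_2}\overline{\fb-\fa}\;dt&\leq\int_{t_1}^{t_2}
 \Big[\|\ell S-\beta g\|^2+\Big(\frac14-\beta\Big)\overline\cD\Big]\frac{dt}\ell\\
 &\quad+\big(C\sqrt\kappa+CN^{-1/3}+o(1)\big)\Lambda+C .
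\end{align*}
By Lemma \ref{deriv},
\[
 \frac d{dt}\overline\cI=\overline{\fb-\fa}
 -\frac{\vartheta'}{2\vartheta}\,\overline{2\tau\fb}.
\]
By \eqref{traces}, replacing $2\tau\fb$ by $\cD$ changes the time integral by
$o(1)\Lambda$. Choose $\kappa$ and $N$ first, and then $\theta$.
\end{proof}

\section{Volume estimates}

We apply Theorem \ref{key} with three scale functions: $\sqrt t$, $T-t$ and $t$.

\begin{proof}[Proof of Theorem \ref{nlc}]
Let $\nu_T$ be the Dirac measure at $x$, and assume $\ep<1$. Constants $C'$ may
depend on $A$, $\ep$ and the flow on $[0,2]$, but not on $x$ or $T$.

The function $\delta(x,T;\cdot)$ is monotone and bounded by $n$. Apply the
pigeonhole principle to the scales $8^{-i}T/A$. For any given $q\in(0,1]$, we
find $\tau_*$ with
\[
 T/C(A,q)\leq2\tau_*\leq T/A,\qquad
 \delta(x,T;\tau_*/4)-\delta(x,T;2\tau_*)\leq q/A .
\]
By monotonicity, $\Fi(x,T;2\tau_*)$ has at least $k$ eigenvalues $\geq1/A$. Let
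$J=[T-\tau_*/2,\,T-\tau_*/4]$, and take $q=q(n,\ep)$ small. Then Lemma
\ref{earlier} shows that, for every $\tau\leq\tau_*/2$, the mean of
$\cD(\cdot,\tau)$ over $J$ is at least $k-\ep$.

Apply \eqref{c4} on $J$, with $\vartheta=\tau_*/4$ and dyadic windows, and sum.
This shows that the mean over $J$ of $\int_0^{\tau_*/32}|\fb-\fa|\,d\tau$ is at
most $C$. On the other hand,
\[
 \cI(t-\sqrt T,t)\geq\int_{\sqrt T}^{\tau_*/32}\fb(t,\tau)\,d\tau,
 \qquad\fa=\frac\cD{2\tau}.
\]
So there is $t_2\in J$ with
\begin{equation}\label{lower}
 \cI(t_2-\tau,t_2)\geq\frac{k-\ep}4\log T-C'\qquad\text{for all }\tau\leq\sqrt T .
\end{equation}

For large $T$, $\vartheta=\sqrt t$ is a scale function on $[1,t_2]$. Apply
Theorem \ref{key} with $\beta=0$. By \eqref{Sint}, the interval $[T/2,t_2]$
contributes at most $C'$. On $[1,T/2]$ we have $\ell=t$, so the coefficient of
$\overline\cD$ vanishes. By \eqref{per},
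\[
 \int_1^{T/2}t\|S\|^2dt=\frac12\big[t\cF+H\big]_1^{T/2}
 \leq\frac12\big(H(T/2)-H(1)\big)+C .
\]
Moreover $H(1)\geq-\log\max K(\cdot,2;\cdot,1)$. Also $\cI(1-\tau,1)$ is at most
the oscillation of $\log K(\cdot,1;\cdot,1-\tau)$, so $\overline\cI(1)\leq C'$.
Hence
\[
 \overline\cI(t_2)\leq\tfrac12H(T/2)+\ep\log T+C' .
\]
With \eqref{lower}, this gives $H(T/2)\geq(\frac k2-3\ep)\log T-C'$. As $\ep$
was arbitrary, both assertions follow.
\end{proof}

The next lemma compares $\cI$ with the metric $d^*_T$.

\begin{lemma}\label{metric}
Let $0<r<\sqrt T$. Distances and diameters refer to $d_T^*$.
\begin{itemize}
\item[(a)] For $T/4\leq s<t\leq T$,
\[
 \cI(s,t)\leq\cI(T/4,T)+\frac n2\log\frac T{t-s}+C .
\]
If the support of $\nu_T$ has diameter at most $\sqrt T/2$, then
$\cI(T/4,T)\leq C$.
\item[(b)] If $k\leq n$ and $\nu_T(E)\leq C(\diam E/\varrho)^k$ for all closed
sets $E$, then $\cI(T-r^2,T)\geq k\log(\varrho/r)-C$.
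\item[(c)] If $\nu_T$ is uniform on $m$ points with mutual distances at least
$\varrho>r$, then $\cI(T-r^2,T)\geq(1-2c_nr/\varrho)\log m-\log2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first claim is obtained by integrating the bounds in Lemma \ref{deriv}.
For the second we use Wang's logarithmic Harnack inequality \cite{Wa}, and
recall its proof. Let $\phi>0$ be a heat solution on $[s,t]$, and let
$\gamma:[s,t]\to M$ be a minimising $g(t)$-geodesic from $y$ to $y'$. By
\eqref{poin}, the derivative of $u\mapsto\int\log\phi\,d\nu_{\gamma(u),t;u}$ is
at least
\[
 X-|\dot\gamma|\sqrt X\geq-|\dot\gamma|^2/4,\qquad
 X=\int|\nabla\log\phi|^2d\nu_{\gamma(u),t;u}.
\]
Take $\phi=d\nu_{y,t;s}/d\nu_{y',t;s}$ at time $s$. Then the relative entropy of
these two measures is at most $d_{g(t)}^2(y,y')/4(t-s)$.

For $x,x'$ in the support of $\nu_T$, (B1) and (B2) give
\[
 \iint d^2_{g(T/2)}\,d\nu_{x,T;T/2}\,d\nu_{x',T;T/2}\leq CT .
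\]
Relative entropy is jointly convex. So the relative entropy of $\nu_{x,T;T/4}$
with respect to $\nu_{x',T;T/4}$, and hence with respect to $\nu_{T/4}$, is at
most $C$.

(b) and (c). At time $T-r^2$ put
$\phi(x,z)=r^{-1}\int d(z,\cdot)\,d\nu_{x,T;T-r^2}$. By (B2), $\E\phi\leq c_n$.
For $\lambda\geq0$, Jensen's inequality gives
\[
 \cI(T-r^2,T)=\E\log\rho\geq-\lambda c_n
 -\log\sup_z\int e^{-\lambda\phi(x,z)}d\nu_T(x).
\]
Also $d_T^*(x,x')\leq r\max\{1,\phi(x,z)+\phi(x',z)\}$ for every $z$. In case
(b) take $\lambda=1$. For $j\geq1$ the set $\{\phi(\cdot,z)\leq j\}$ has
diameter at most $2jr$, so the integral is at most $C(r/\varrho)^k$. In case (c)
take $\lambda=(2r/\varrho)\log m$. At most one of the points has
$\phi(\cdot,z)<\varrho/2r$, so the integral is at most $2/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
Let $j=k-\lfloor n/8\rfloor$. If $j\leq0$, use Theorem \ref{nlc} with $k=0$. So
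let $j\geq1$, and put $\varrho=\frac14\min\{w,1\}\sqrt T$.

We use two facts about a compact metric space. If every ball of radius $\varrho$
has $k$-dimensional Hausdorff content at most $c(k)\varrho^k$, then
$\UW_{k-1}\leq\varrho$ \cite{LLNR,Pa}. A compact set of content $\alpha>0$
carries a probability measure which gives each set $E$ mass at most
$C(k)(\diam E)^k/\alpha$ (Frostman's lemma, \cite[8.16--8.17]{Ma}). So there is
a measure $\nu_T$, supported in a $d_T^*$-ball of radius $\varrho$, to which
Lemma \ref{metric}(b) applies.

Let $t_1=T/2$ and $t_2=T-\frac12e^{-\Lambda_0}T$, where $\Lambda_0$ will be
chosen below. Apply Theorem \ref{key} with $\vartheta=\ell=T-t$ and
$\beta=\frac14$, and with $\frac1{100}$ in place of $\ep$. The coefficient of
$\overline\cD$ is $\frac12$. By \eqref{per},
\[
 \int_{t_1}^{t_2}\big\|\ell S-\tfrac14g\big\|^2\,\frac{dt}\ell
 =\frac12\big[\ell\cF\big]_{t_1}^{t_2}+\frac n{16}\Lambda_0
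 \leq\frac n{16}\Lambda_0+C .
\]
Lemma \ref{metric}(a) gives $\overline\cI(t_1)\leq C$. By monotonicity and Lemma
\ref{metric}(b),
\[
 \overline\cI(t_2)\geq\cI(T-e^{-\Lambda_0}T,T)\geq\frac k2\Lambda_0-C(w).
\]
Choosing $\Lambda_0=\Lambda_0(n,w)$ large, we conclude that
\[
 \max_{[t_1,t_2]}\overline\cD\ \geq\ k-\frac n8-\frac1{40}\ \geq\ j-\frac9{10}.
\]
Thus there is a point $(x,t)$, with $t\in[t_1,t_2]$, at which
$\delta(x,t;\theta^2\ell(t))\geq j-\frac9{10}$. The eigenvalues of $\Fi$ are at
most one. So the $j$-th largest is at least $1/10n$, at this scale and at all
smaller ones. Theorem \ref{nlc} therefore applies at $(x,t)$, with
$A=A(n,w)$. It gives $\vol(M,g(t/2))\geq t^{(j-\ep)/2}$ for large $T$. Finally
$\vol(M,g(T/4))\geq2^{-n/2}\vol(M,g(t/2))$, since $\Sc\geq-n/2t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k=\nil(M)$. If $k=0$, use Theorem \ref{nlc}. Otherwise let $w_n$ be as in
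Lemma \ref{marg}. Suppose that $\UW_{k-1}(M,d_T^*)<w_n\sqrt T$ for some $T$.
The components of the sets of a corresponding cover then form a virtually
nilpotent cover of multiplicity at most $k$. This contradicts the definition of
$k$. So Theorem \ref{width} applies for all large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
We may assume $w,\ep<1$. Let $\nu_T$ be uniform on a maximal
$w\sqrt T$-separated set, with $m$ points. Apply Lemma \ref{metric}(c) with
$r=\ep w\sqrt T/2c_n$, and then (a). This gives
\[
 \cI(T/4,T)\geq(1-\ep)\log m-C(w,\ep).
\]
Now apply Theorem \ref{key} on $[1,T/2]$, with $\vartheta=t$ and
$\beta=-\frac14$. The coefficient of $\overline\cD$ vanishes, and
\[
 \int_1^{T/2}\big\|tS+\tfrac14g\big\|^2\,\frac{dt}t
 =\frac12\big[t\cF\big]_1^{T/2}+\frac n{16}\log\frac T2 .
\]
Hence $\cI(T/4,T)\leq\overline\cI(T/2)\leq(\frac n{16}+\ep)\log T+C'$, with
$C'$ independent of $T$. As $\ep$ was arbitrary, the theorem follows.
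\end{proof}

\appendix
\section{Notes on the fundamental group}

We need a Margulis lemma for the metric $d^*_T$. It follows by the argument of
Breuillard, Green and Tao for spaces with bounded packing. We use their
Corollary 11.2 in \cite{BGT}: for every $k_0$ there is $k_1$ with the following
property. Let $\Gamma_0$ be generated by a finite symmetric set $\Sigma\ni1$. If
there is a finite set $A\subset\Gamma_0$ with $|A^2|\leq k_0|A|$ and
$\Sigma^{k_1}\subset A$, then $\Gamma_0$ is virtually nilpotent.

\begin{lemma}\label{marg}
There is $w_n>0$ such that, for any solution on $M^n\times[0,T]$, every path
connected open set of $d_T^*$-diameter less than $w_n\sqrt T$ is virtually
nilpotent.
\end{lemma}

\begin{proof}
Scale so that $T=1$. Let $U$ be such a set, of diameter less than $w$, and let
$x\in U$. Lift the flow to the universal cover $\ti M$. The lifted flow has
bounded geometry. So (B1), (B2) and Lemma \ref{metric}, for finitely supported
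$\nu_T$, remain valid there (compare \cite[Appendix]{Ba3}). Let $\ti d^*$ be the
corresponding metric and $\ti x$ a lift of $x$. The function
$|\gamma|=\ti d^*(\ti x,\gamma\ti x)$ on $\pi_1(M)$ is symmetric and
subadditive. We make three observations.

(i) A $\frac18$-separated subset of $(\ti M,\ti d^*)$ of diameter at most
$\frac12$ has at most $k_0(n)$ points. This follows from Lemma \ref{metric}(a)
and (c), with $r=1/(32c_n)$. It is also a case of \cite[Theorem 9.11]{Ba1}.

(ii) Only finitely many $\gamma$ have $|\gamma|\leq\frac14$. Indeed, by (B1) and
(B2), they move a centre of $\nu_{\ti x,1;1/2}$ a bounded distance.

(iii) Every lift $\ti y$ of a point $y\in U$ is within $(1+4c_n)w$ of the orbit
of $\ti x$. To see this, take centres for $\ti x$ and $\ti y$ at time $1-w^2$.
They project to centres for $x$ and $y$, whose distance is at most $(1+2c_n)w$.
After translating $\ti x$, the same bound holds in $\ti M$. The triangle
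inequality for $W_1$ gives the claim.

Let $\Sigma=\{\gamma:|\gamma|\leq(3+8c_n)w\}$, and let $\Gamma_0$ be the group
it generates. Lift a loop in $U$ based at $x$, and divide it into arcs of length
at most $w$. Applying (iii) at the division points, we see that the class of the
loop is a product of elements of $\Sigma$. So the image of $\pi_1(U)$ lies in
$\Gamma_0$.

Let $A=\{\gamma\in\Gamma_0:|\gamma|\leq\frac18\}$, which is finite by (ii). By
(i), $A^2$ is covered by $k_0$ left translates of $A$. If
$(3+8c_n)k_1w\leq\frac18$, then $\Sigma^{k_1}\subset A$. So $\Gamma_0$ and all
its subgroups are virtually nilpotent.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba4} R. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow:
introduction}, Geom. Topol. 22 (2018).
\bibitem{Ba1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow
background}, arXiv:2008.07093.
\bibitem{Ba2} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci
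flows}, arXiv:2009.03243.
\bibitem{Ba3} R. Bamler, \emph{On the fundamental group of non-collapsed ancient
Ricci flows}, arXiv:2110.02254.
\bibitem{BZ} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds
in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of
approximate groups}, Publ. Math. IH\'ES 116 (2012).
\bibitem{CK} B. Chow and R. Koirala, preprint (2026), Theorem 7.10, as described
in the introduction of \cite{Li}.
\bibitem{FZZ} F. Fang, Y. Zhang and Z. Zhang, \emph{Non-singular solutions to
the normalized Ricci flow equation}, Math. Ann. 340 (2008).
\bibitem{FL} H. Fang and Y. Li, \emph{Singular sets in noncollapsed Ricci flow
limit spaces}, arXiv:2510.26317.
\bibitem{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math.
IH\'ES 56 (1982).
\bibitem{Ha} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature},
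J. Differential Geom. 17 (1982).
\bibitem{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities
and an $\ep$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67
(2014).
\bibitem{IK} T. Ilmanen and D. Knopf, \emph{A lower bound for the diameter of
solutions to the Ricci flow with nonzero $H^1(M^n;\R)$}, Math. Res. Lett. 10
(2003).
\bibitem{Li} Y. Li, \emph{Bi-Lipschitz heat coordinates and $L^1$-curvature
estimates for Ricci flows}, arXiv:2612.28094.
\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky and R. Rotman,
\emph{Filling metric spaces}, Duke Math. J. 171 (2022).
\bibitem{Lo} J. Lott, \emph{Dimensional reduction and the long-time behavior of
Ricci flow}, Comment. Math. Helv. 85 (2010).
\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean
spaces}, Cambridge University Press, 1995.
\bibitem{MT} R. McCann and P. Topping, \emph{Ricci flow, entropy and optimal
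transportation}, Amer. J. Math. 132 (2010).
\bibitem{OA} OpenAI, \emph{Bounded scalar curvature and smooth extension of
four-dimensional Ricci flow}, preprint (2026), github.com/openai/math.
\bibitem{Pa} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30
(2020).
\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its
geometric applications}, arXiv:math/0211159.
\bibitem{Ru} D. Ruelle, \emph{An inequality for the entropy of differentiable
maps}, Bol. Soc. Brasil. Mat. 9 (1978).
\bibitem{Si} M. Simon, \emph{Some integral curvature estimates for the Ricci
flow in four dimensions}, arXiv:1504.02623.
\bibitem{Wa} F.-Y. Wang, \emph{Harnack inequalities on manifolds with boundary
and applications}, J. Math. Pures Appl. 94 (2010).
\bibitem{ZZ} Y. Zhang and Z. Zhang, \emph{A note on the Hitchin--Thorpe
inequality and Ricci flow on 4-manifolds}, arXiv:0903.2539.
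\end{thebibliography}
\end{document}
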